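\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\IN}{\mathbb{N}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\title{Sharp restricted isometry bounds for\\ bounded orthonormal systems\\ and Pauli measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent The restricted isometry constant measures how well a family of linear measurements preserves the length of sparse signals. We prove that it is at most $\delta$ for $k$-sparse vectors after $O(\delta^{-2}k\log(2k)\log(eN/k))$ random samples of any uniformly bounded orthonormal system of $N$ functions. For $d\times d$ matrices of rank $r$, we show that $O(\delta^{-2}rd\log(2d)\log(ed/r))$ random Pauli measurements suffice. Matching lower bounds for the Walsh system and for Pauli measurements show that both estimates are optimal in the sparsity, the dimension and the accuracy. This closes the gap between the upper bound of Haviv and Regev and the lower bound of B\l asiok, Lopatto, Luh, Marcinek and Rao, and it improves the bound $O(rd\log^6 d)$ of Liu. The proof counts sparse approximants at all dyadic scales at once, which replaces a weak $\ell_2$-estimate by a strong one. The same method sharpens a theorem of Gu\'edon, Mendelson, Pajor and Tomczak-Jaegermann on large subsets of orthonormal systems.
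\end{abstract}

\section{Introduction and main result}

A linear map has the restricted isometry property if it almost preserves the Euclidean norm of all sparse vectors. This property guarantees stable recovery by $\ell_1$-minimization and is one of the basic notions of compressed sensing \cite{CT06,FR13}. It also governs fast dimension reduction \cite{KW11}, the list decoding of random linear codes \cite{CGV13} and, in its version for matrices of low rank, quantum state tomography \cite{Liu11}. For Gaussian measurements, the number of samples it requires is well understood. In most applications, however, one can only evaluate a given system of functions or observables at random. The question of how many such samples are needed goes back to Cand\`es and Tao \cite{CT06}.

We treat two settings in parallel. Each consists of a complex Hilbert space $\mathcal H$, a set $\Sigma\subset\mathcal H$ of signals, and a random element $a\in\mathcal H$ with
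\[
\IE|\ip{a}{x}|^2=\|x\|_2^2\quad\text{for all }x\in\mathcal H.
\]
\begin{enumerate}
\item[(V)] (vectors) Here $\mathcal H=\IC^N$ and $1\le k\le N$. The set $\Sigma$ consists of the vectors with $\|x\|_2\le1$ and at most $k$ non-zero entries, and $\|a\|_\infty\le K$.
\item[(M)] (matrices) Here $\mathcal H=\IC^{d\times d}$ with $\ip{a}{x}=\tr(ax^*)$, and $1\le r\le d$. The set $\Sigma$ consists of the matrices with Hilbert--Schmidt norm $\|x\|_2\le 1$ and rank at most $r$, and the operator norm of $a$ is at most $K\sqrt d$.
\end{enumerate}
In both cases necessarily $K\ge1$. For independent copies $a_1,\dots,a_m$ of $a$, the restricted isometry constant is
\[
\Delta_m:=\sup_{x\in\Sigma}\Big|\frac1m\sum_{i=1}^m|\ip{a_i}{x}|^2-\|x\|_2^2\Big|.
\]

Setting (V) contains $a=(\varphi_1(\omega),\dots,\varphi_N(\omega))$, where $\varphi_1,\dots,\varphi_N$ are orthonormal on a probability space and bounded by $K$, and $\omega$ is a random point. Random rows of the discrete Fourier matrix are an example with $K=1$. So is the \emph{Walsh system}, for which $N=2^n$ and $a=((-1)^{\omega\cdot y})_{y\in\IF_2^n}$ with $\omega$ uniform in $\IF_2^n$. The main example of (M), again with $K=1$, is given by \emph{Pauli measurements}. There $d=2^n$ and $a=\sqrt d\,P$, where $P$ is uniform among the $4^n$ tensor products of $n$ factors, each of which is the identity or a Pauli matrix.

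Let us recall the known results in setting (V) for fixed $K$ and fixed accuracy. Cand\`es and Tao \cite{CT06} showed that $k\log^6N$ samples suffice, up to a constant. Rudelson and Vershynin \cite{RV08} reduced this to $k\log^2k\,\log(k\log N)\log N$, Cheraghchi, Guruswami and Velingker \cite{CGV13} to $k\log^3k\log N$, and Bourgain \cite{Bou14} obtained $k\log k\log^2N$. Haviv and Regev \cite{HR17} then proved that
\begin{equation}\label{eq:HR}
m\gtrsim k\log^2k\,\log N
\end{equation}
is sufficient. In the other direction, B\l asiok, Lopatto, Luh, Marcinek and Rao \cite{BLLMR23} showed that the Walsh system requires
\begin{equation}\label{eq:BLLMR}
m\gtrsim k\log k\,\log(N/k),
\end{equation}
provided that $k$ and $N/k$ exceed a fixed power of $\log N$. The aim of this paper is to close the gap between \eqref{eq:HR} and \eqref{eq:BLLMR}, and to solve the corresponding problem for matrices.

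\begin{thm}\label{thm:main}
Put
\[
(\kappa,L):=\begin{cases}\big(K^2k,\ \log(eN/k)\big)&\colon\text{in setting (V)},\\[1mm]
\big(K^2dr,\ \log(ed/r)\big)&\colon\text{in setting (M)},\end{cases}
\qquad \theta:=\frac{\kappa L\log(2\kappa)}{m}.
\]
Then the following statements hold.
\begin{enumerate}
\item[\emph{(I)}] For all $m\in\IN$, we have $\IE\Delta_m\lesssim\sqrt\theta+\theta$.
\item[\emph{(II)}] For $\delta,\eta\in(0,1)$, we have $\IP(\Delta_m>\delta)\le\eta$ whenever
\[
m\ge C\delta^{-2}\kappa\big(L\log(2\kappa)+\log(1/\eta)\big).
\]
\item[\emph{(III)}] For the Walsh system with $N\ge4$ and $2\le k\le N$, we have $\IE\Delta_m\gtrsim\min\{1,\sqrt\theta\}$. Hence, for $\theta\le1$,
\[
\IE\Delta_m\asymp\sqrt{\frac{k\log(2k)\log(eN/k)}{m}}.
\]
\item[\emph{(IV)}] For Pauli measurements with $d\ge2$ and $1\le r\le d$, we have $\IE\Delta_m\gtrsim\min\{1,\sqrt\theta\}$. Hence, for $\theta\le1$,
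\[
\IE\Delta_m\asymp\sqrt{\frac{rd\log(2d)\log(ed/r)}{m}}.
\]
\end{enumerate}
The constant $C$ and all implicit constants are absolute.
\end{thm}

\begin{remark}
We compare Theorem~\ref{thm:main} with the literature known to us, which may not include the most recent preprints.
\begin{enumerate}
\item In setting (V), the sharpest form of \eqref{eq:HR} is due to Brugiapaglia, Dirksen, Jung and Rauhut \cite{BDJR21}, who need $\delta^{-2}\kappa\log^2(\kappa/\delta)\log(eN)$ samples. Part (II) removes one logarithm, removes $\delta$ from the other, and replaces $\log(eN)$ by $\log(eN/k)$.
\item In setting (M), Liu \cite{Liu11} proved that $\delta^{-2}K^2rd\log^6d$ measurements suffice, up to a constant.
\item Part (III) uses the same test vectors as \cite{BLLMR23}, namely indicators of subspaces. That paper even finds a sparse vector in the kernel when $m$ is below the threshold \eqref{eq:BLLMR}. What (III) adds is the dependence on the accuracy and the full range of $k$.
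\item The upper bounds cannot be improved for the class of systems with $K=1$, but an individual system may need fewer samples. In particular, we prove no matching lower bound for the Fourier matrix of a cyclic group. We also do not claim that $K$ is needed inside the logarithm.
\end{enumerate}
\end{remark}

The upper bounds follow from an inequality for Gaussian processes, which we state separately. A real normed space $E$ is called \emph{$2$-smooth with constant $S\ge1$} if
\begin{equation}\label{eq:smooth}
\|h+b\|^2+\|h-b\|^2\le2\|h\|^2+2S^2\|b\|^2\quad\text{for all }h,b\in E.
\end{equation}

\begin{thm}\label{thm:gauss}
Let $E$ be finite-dimensional and $2$-smooth with constant $S$. Let $a_1,\dots,a_m\in B_E$, $T\subset B_{E^*}$ and $\sigma\ge1$ be such that $\sum_{i=1}^m\ip{a_i}{x}^2\le\sigma^2$ for all $x\in T$. Then
\[
\IE\sup_{x\in T}\Big|\sum_{i=1}^mg_i\ip{a_i}{x}^2\Big|
\lesssim S\sigma\sqrt{\log\Big(2+\frac{m}{\min\{S,\sigma\}^2}\Big)},
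\]
where $g_1,\dots,g_m$ are independent standard Gaussian variables.
\end{thm}

For Euclidean $E$, such an estimate is due to Rudelson \cite{Rud99}. Gu\'edon, Mendelson, Pajor and Tomczak-Jaegermann \cite{GMPT08} extended it to smooth spaces, with $\sqrt{\log m}$ and a higher power of $S$. For us $S^2=L$ is itself a logarithm, so the linear dependence on $S$ is essential.

Our argument has a parallel in the work of Prochno, Sonnleitner and Vyb\'iral \cite{PSV24} on the Lorentz spaces $\ell_{p,u}^n$. They describe entropy numbers through sparse approximation. They also show that, when the first indices of two Lorentz spaces agree, all dyadic blocks contribute and the second indices determine a power of the logarithm. The restricted isometry problem resembles a critical case of this kind. Approximating a signal at each scale separately controls the approximants only in $\ell_{2,\infty}$. We construct nested sparse approximants which are controlled in $\ell_{2,2}=\ell_2$, and the difference is exactly the surplus logarithm in \eqref{eq:HR}.

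Three ideas come from earlier work. The splitting of the measurements into level sets is taken from Bourgain \cite{Bou14} and Haviv and Regev \cite{HR17}. The approximants are produced by the generalized perceptron algorithm of Grove, Littlestone and Schuurmans \cite{GLS01}, whose mistake bound was used by Zhang \cite{Zha02} to estimate covering numbers at a single scale. Finally, the principle that uniform convexity makes the contributions of different scales summable underlies Talagrand's ellipsoid theorem \cite[Section~4.1]{Tal21} and is also at work in \cite{GMPT08}.

Section~\ref{sec:sparse} constructs the approximants, and Section~\ref{sec:gauss} contains the proof of Theorem~\ref{thm:gauss}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. In Section~\ref{sec:subsets}, we apply the same estimate to large subsets of orthonormal systems.

\medskip
\textbf{Notation.} We write $A\lesssim B$ if $A\le CB$ for an absolute constant $C$, and $A\asymp B$ if also $B\lesssim A$. The unit ball of $E$ is $B_E$, and $\ip{h}{x}$ also denotes the value of $x\in E^*$ at $h\in E$. For matrices, $\|\cdot\|_q$ is the Schatten norm. The exponent conjugate to $q$ is $q'$. Logarithms are natural, and $(\varepsilon_i)$ are independent random signs.

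\section{Sparse approximation in smooth normed spaces}\label{sec:sparse}

We begin with some background. By Ball, Carlen and Lieb \cite{BCL94}, for $2\le q<\infty$ the real and complex spaces $L_q$ and the Schatten class with exponent $q$ satisfy \eqref{eq:smooth} with $S^2=q-1$. The same then holds for their real subspaces.

Throughout this section and the next, $E$ is finite-dimensional and $2$-smooth with constant $S$. We put $\Phi(h):=\frac12\|h\|^2$ and fix, for every $h\in E$, a subgradient $D(h)\in E^*$ of the convex function $\Phi$ at $h$.

\begin{lem}\label{lem:smooth}
The following estimates hold.
\begin{enumerate}[label=(\roman*)]
\item For $h,b\in E$, we have $\Phi(h+b)\le\Phi(h)+\ip{b}{D(h)}+S^2\|b\|^2$.
\item For $b_1,\dots,b_n\in B_E$, we have $\IE\|\sum_{i=1}^ng_ib_i\|\le S\sqrt n$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:smooth}, $\Phi(h+b)+\Phi(h-b)\le2\Phi(h)+S^2\|b\|^2$. Since $\Phi(h-b)\ge\Phi(h)-\ip{b}{D(h)}$, we obtain (i). The symmetry of $g_i$ and \eqref{eq:smooth} give $\IE\|h+g_ib_i\|^2\le\|h\|^2+S^2$. Now (ii) follows by induction and Jensen's inequality.
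\end{proof}

Fix $a_1,\dots,a_m\in B_E$. With integer vectors $z^1,\dots,z^j\in\IZ^m$ we associate
\[
h(z^1,\dots,z^j):=\frac1{2S^2}\sum_{l=1}^j2^{-l}\sum_{i=1}^mz^l_ia_i\in E
\]
and the vector $y(z^1,\dots,z^j)\in\IR^m$ with entries
\[
y_i(z^1,\dots,z^j):=\ip{a_i}{D(h(z^1,\dots,z^j))}.
\]
The next result shows that these vectors approximate the measurements of every $x\in B_{E^*}$, with one bound on the sparsity for all scales together.

\begin{prop}\label{pro:sparse}
For every $x\in B_{E^*}$ there are $z^1,z^2,\ldots\in\IZ^m$ such that
\begin{equation}\label{eq:approx}
\max_{1\le i\le m}\big|\ip{a_i}{x}-y_i(z^1,\dots,z^j)\big|\le2^{-j}\quad\text{for all }j\in\IN
\end{equation}
and
\begin{equation}\label{eq:budget}
\sum_{j=1}^\infty4^{-j}\|z^j\|_1\le2S^2.
\end{equation}
\end{prop}
\begin{proof}
Let $\Psi(h):=\Phi(h)-\ip{h}{x}$. Then $\Psi(0)=0$ and $\Psi(h)\ge\frac12\|h\|^2-\|h\|\ge-\frac12$.

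We start from $h=0$ and run through stages $j=1,2,\dots$, each beginning with the vector $h$ left by the previous one. In stage $j$, as long as there are an index $i$ and a sign $\epsilon$ with $\epsilon\ip{a_i}{x-D(h)}>2^{-j}$, we replace $h$ by $h+b$, where
\[
b:=\epsilon\,\frac{2^{-j}}{2S^2}\,a_i.
\]
By Lemma~\ref{lem:smooth}~(i), such a step satisfies
\[
\Psi(h+b)-\Psi(h)\le\ip{b}{D(h)-x}+S^2\|b\|^2\le-\frac{4^{-j}}{2S^2}+\frac{4^{-j}}{4S^2}=-\frac{4^{-j}}{4S^2}.
\]
Hence stage $j$ ends after a finite number $n_j$ of steps. Since the total decrease of $\Psi$ is at most $\frac12$, we have $\sum_j4^{-j}n_j\le2S^2$.

Let $z_i^j$ be the sum of the signs used with the index $i$ in stage $j$. Then $\|z^j\|_1\le n_j$, which gives \eqref{eq:budget}. At the end of stage $j$ we have $h=h(z^1,\dots,z^j)$, and the stopping rule is \eqref{eq:approx}.
\end{proof}

\begin{remark}
Let $t$ be the sequence in which $2^{-j}$ occurs $n_j$ times. The proof shows that $\|t\|_{\ell_2}\lesssim S$. Starting afresh at each scale would give only $n_j\lesssim4^jS^2$, that is, $\|t\|_{\ell_{2,\infty}}\lesssim S$. On $J$ dyadic blocks these two quasi-norms can differ by a factor of order $\sqrt J$; compare case (III.2) of \cite[Theorem~1]{PSV24}.
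\end{remark}

\section{The size of a quadratic Gaussian process}\label{sec:gauss}

We use two classical facts, see \cite[Chapter~8]{FR13} and \cite[Chapter~3]{LT91}. The Sudakov--Fernique inequality states that centered Gaussian processes with $\IE(G_u-G_v)^2\le\IE(G'_u-G'_v)^2$ for all $u,v$ satisfy $\IE\sup_uG_u\le\IE\sup_uG'_u$. Gaussian concentration states that a $\lambda$-Lipschitz function $F$ on $\IR^m$ satisfies $\IP(F(g)>\IE F(g)+\lambda t)\le e^{-t^2/2}$ for $t\ge0$.

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Put
\[
\beta:=\log\Big(2+\frac m{\min\{S,\sigma\}^2}\Big),\qquad J:=\lceil\beta\rceil.
\]
Then $e^{-\beta}\le\frac12$ and
\begin{equation}\label{eq:beta}
4^{-J}m\le e^{-\beta}m\le\min\{S,\sigma\}^2.
\end{equation}

\noindent\emph{Step 1. Counting the approximants.} By a \emph{code} we mean a tuple $z=(z^1,\dots,z^j)$ of vectors in $\IZ^m$ of length $1\le j\le J+1$. Its weight is
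\[
w(z):=\beta\sum_{l=1}^j\|z^l\|_1+5jS^2.
\]
By \eqref{eq:beta},
\[
\sum_{u\in\IZ^m}e^{-\beta\|u\|_1}=\Big(1+\frac{2e^{-\beta}}{1-e^{-\beta}}\Big)^m\le e^{4me^{-\beta}}\le e^{4S^2}.
\]
Summing over all codes and using $S\ge1$, we get
\begin{equation}\label{eq:kraft}
\sum_ze^{-w(z)}\le\sum_{j=1}^\infty e^{-jS^2}\le1.
\end{equation}
To a code $z$ of length $j$ we attach the set $I(z)$ of all $i\in\{1,\dots,m\}$ such that
\begin{itemize}
\item $|y_i(z^1,\dots,z^l)|\le2^{1-l}$ for all $1\le l<j$, and
\item $|y_i(z^1,\dots,z^j)|>2^{1-j}$, where this condition is omitted if $j=J+1$.
\end{itemize}
These sets do not depend on the Gaussian variables.

\medskip
\noindent\emph{Step 2. A simultaneous bound for all codes.} The function $\phi_j(t):=\min\{t^2,36\cdot4^{-j}\}$ is Lipschitz with constant $12\cdot2^{-j}$. For a code $z$ of length $j$, let
\[
Z(z):=\sup_{x\in B_{E^*}}\Big|\sum_{i\in I(z)}g_i\,\phi_j(\ip{a_i}{x})\Big|.
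\]
The process inside the modulus is symmetric and vanishes at $x=0$. Therefore, $\IE Z(z)$ is at most twice its expected supremum. The Sudakov--Fernique inequality and Lemma~\ref{lem:smooth}~(ii) give
\[
\IE Z(z)\le24\cdot2^{-j}\,\IE\Big\|\sum_{i\in I(z)}g_ia_i\Big\|\le24\cdot2^{-j}S\sqrt{|I(z)|}.
\]
Moreover, $Z(z)$ is a Lipschitz function of $g$ with constant $36\cdot4^{-j}\sqrt{|I(z)|}$. Let $\xi\in[0,\infty]$ be the smallest number such that, for every $j$ and every code $z$ of length $j$,
\begin{equation}\label{eq:all-codes}
Z(z)\le2^{-j}\sqrt{|I(z)|}\,\Big(24S+36\cdot2^{-j}\big(\sqrt{2w(z)}+\xi\big)\Big).
\end{equation}
By Gaussian concentration and \eqref{eq:kraft},
\[
\IP(\xi>t)\le\sum_ze^{-(\sqrt{2w(z)}+t)^2/2}\le e^{-t^2/2},\quad t\ge0.
\]
Thus $\IE\xi\le2$.

\medskip
\noindent\emph{Step 3. Summation over the scales.} Let $x\in T$ and $f_i:=\ip{a_i}{x}$. Take $z^1,z^2,\dots$ from Proposition~\ref{pro:sparse}, and put
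\[
I_j:=I(z^1,\dots,z^j),\qquad w_j:=w(z^1,\dots,z^j),\qquad1\le j\le J+1.
\]
The sets $I_1,\dots,I_{J+1}$ partition $\{1,\dots,m\}$. If $i\in I_j$, then $|f_i|\le6\cdot2^{-j}$. For $j\ge2$ this follows from \eqref{eq:approx} at the scale $j-1$, and for $j=1$ it follows from $|f_i|\le1$. Hence $f_i^2=\phi_j(f_i)$ on $I_j$.

If $i\in I_j$ and $j\le J$, then \eqref{eq:approx} also gives $|f_i|>2^{-j}$. Together with \eqref{eq:beta}, this yields
\begin{equation}\label{eq:sizes}
\sum_{j=1}^{J+1}4^{-j}|I_j|\le\sum_{i=1}^mf_i^2+4^{-J}m\le2\sigma^2.
\end{equation}
By \eqref{eq:budget}, the weights satisfy
\begin{equation}\label{eq:weights}
\sum_{j=1}^{J+1}4^{-j}w_j\le\frac43\,\beta\sum_{l=1}^\infty4^{-l}\|z^l\|_1+5S^2\sum_{j=1}^\infty j4^{-j}\lesssim\beta S^2.
\end{equation}
We now apply \eqref{eq:all-codes} on each $I_j$ and then the Cauchy--Schwarz inequality. By \eqref{eq:sizes} and \eqref{eq:weights},
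\begin{align*}
\Big|\sum_{i=1}^mg_if_i^2\Big|
&\le\sum_{j=1}^{J+1}Z(z^1,\dots,z^j)\\
&\lesssim\Big(\sum_{j=1}^{J+1}4^{-j}|I_j|\Big)^{1/2}\Big((J+1)S^2+\sum_{j=1}^{J+1}4^{-j}w_j+\xi^2\Big)^{1/2}\\
&\lesssim\sigma\big(S\sqrt\beta+\xi\big).
\end{align*}
The last expression does not depend on $x$. Taking the supremum over $T$ and then the expectation completes the proof.
\end{proof}

A direct use of Theorem~\ref{thm:gauss} would leave a factor $\log(1/\delta)$ in Theorem~\ref{thm:main}, because $m$ appears inside the logarithm. For finite sets $T$, we can avoid this by subsampling.

\begin{prop}\label{pro:finite}
Let $s\ge2$, let $T\subset B_{E^*}$ satisfy $\log|T|\le sS^2$, and let $a_1,\dots,a_m\in B_E$. Put $v:=\max_{x\in T}\frac1m\sum_{i=1}^m\ip{a_i}{x}^2$. Then
\[
\IE\max_{x\in T}\Big|\frac1{\sqrt m}\sum_{i=1}^mg_i\ip{a_i}{x}^2\Big|\lesssim S\sqrt{\log s}\,\sqrt{v+1/s}.
\]
\end{prop}
\begin{proof}
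Let $U\subset[0,1]^m$ consist of $0$ and the vectors $(\ip{a_i}{x}^2)_{i=1}^m$ with $x\in T$. Then $|U|\le e^{2sS^2}$. Draw $n:=\lceil4s^5S^2\rceil$ indices $i_1,\dots,i_n$ independently and uniformly from $\{1,\dots,m\}$.

Consider the functions $i\mapsto u_i$ and $i\mapsto(u_i-u_i')^2$ for $u,u'\in U$. There are at most $e^{5sS^2}$ of them, and they take values in $[0,1]$. By Hoeffding's inequality, the sample mean of any one of them differs from its mean over $\{1,\dots,m\}$ by more than $s^{-2}$ with probability at most $2e^{-2n/s^4}\le2e^{-8sS^2}$. We may therefore fix indices for which all these differences are at most $s^{-2}$.

Let $(\gamma_u)_{u\in U}$ be further independent standard Gaussian variables, and put
\[
G_u:=\frac1{\sqrt m}\sum_{i=1}^mg_iu_i,\qquad G'_u:=\frac1{\sqrt n}\sum_{l=1}^ng_lu_{i_l}+\frac{\gamma_u}s.
\]
By the choice of the indices, the increments of $G'$ dominate those of $G$. Since $0\in U$, we obtain
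\[
\IE\max_{u\in U}|G_u|\le2\,\IE\max_{u\in U}G_u\le2\,\IE\max_{u\in U}G'_u.
\]
To the first term of $G'$ we apply Theorem~\ref{thm:gauss}, with the vectors $a_{i_1},\dots,a_{i_n}$ and with $\sigma^2:=n(v+1/s)\ge S^2$. As $\log(2+n/S^2)\lesssim\log s$, this term contributes at most a constant times $S\sqrt{\log s}\sqrt{v+1/s}$. The second term contributes at most $s^{-1}\sqrt{2\log|U|}\le2S/\sqrt s$.
\end{proof}

We pass to empirical processes by the usual symmetrization argument, as in \cite{Rud99,RV08}.

\begin{cor}\label{cor:empirical}
Let $a,a_1,\dots,a_m$ be independent and identically distributed in $B_E$. Let $T\subset B_{E^*}$ and $s>0$ be such that $\IE\ip{a}{x}^2\le1/s$ for all $x\in T$. Then
\[
Z:=\sup_{x\in T}\Big|\frac1m\sum_{i=1}^m\ip{a_i}{x}^2-\IE\ip{a}{x}^2\Big|
\]
satisfies
\[
s\,\IE Z\lesssim\sqrt\vartheta+\vartheta,\qquad\text{where }\vartheta:=\frac{sS^2\Lambda}m\text{ and }\Lambda:=\log(2m).
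\]
If $s\ge2$ and $\log|T|\le sS^2$, then the same holds with $\Lambda:=\log s$.
\end{cor}
\begin{proof}
Symmetrization and the comparison of signs with Gaussian variables give
\[
\IE Z\le\frac2m\,\IE\sup_{x\in T}\Big|\sum_{i=1}^m\varepsilon_i\ip{a_i}{x}^2\Big|
\le\frac{\sqrt{2\pi}}m\,\IE\sup_{x\in T}\Big|\sum_{i=1}^mg_i\ip{a_i}{x}^2\Big|.
\]
We condition on $a_1,\dots,a_m$ and note that $v:=\sup_{x\in T}\frac1m\sum_i\ip{a_i}{x}^2\le Z+1/s$. For the first claim we use Theorem~\ref{thm:gauss} with $\sigma^2=mv+1$, and for the second we use Proposition~\ref{pro:finite}. In both cases, Jensen's inequality yields
\[
\IE Z\lesssim\sqrt{\frac{S^2\Lambda}m}\,\Big(\IE Z+\frac1s+\frac1m\Big)^{1/2}.
\]
Since $s/m\lesssim\vartheta$, the finite number $A:=s\,\IE Z$ satisfies $A^2\lesssim\vartheta(A+1+\vartheta)$. This implies $A\lesssim\sqrt\vartheta+\vartheta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

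We start with the upper bounds, which we prove for both settings at the same time.

\begin{proof}[Proof of (I)]
\emph{Step 1. Reduction to a finite set.} The set $\Sigma$ contains a $\frac18$-net $\mathcal N$ with respect to $\|\cdot\|_2$ such that
\begin{equation}\label{eq:net}
\log|\mathcal N|\le20\kappa L.
\end{equation}
In setting (V), the volume bound on each support gives $|\mathcal N|\le\binom Nk17^{2k}$. In setting (M), write $x\in\Sigma$ as $UWV^*$, where $U,V\in\IC^{d\times r}$ have operator norm at most one and $W$ is real diagonal with $\|W\|_2\le1$. Replacing each factor by a point of a $\frac1{24}$-net of the corresponding unit ball gives $|\mathcal N|\le49^{4dr+r}$. In both cases \eqref{eq:net} follows.

Consider the symmetric real-bilinear form
\[
B(x,y):=\frac1m\sum_{i=1}^m\re\ip{a_i}{x}\re\ip{a_i}{y}-\IE\big[\re\ip{a}{x}\re\ip{a}{y}\big],
\]
and put $\Gamma:=\sup_{x,y\in\Sigma}|B(x,y)|$. Since $|\ip{a}{x}|^2=(\re\ip{a}{x})^2+(\re\ip{a}{\mathrm ix})^2$ and $\mathrm i\Sigma=\Sigma$, we have $\Delta_m\le2\Gamma$.

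If $x,x'\in\Sigma$ and $\|x-x'\|_2\le\frac18$, then $x-x'$ is a sum of two elements of $\frac18\Sigma$. This is seen by splitting its support or its singular value decomposition. Hence replacing both arguments of $B$ by nearest points of $\mathcal N$ changes its value by at most $\Gamma/2$, so that $\Gamma\le2\max_{x,y\in\mathcal N}|B(x,y)|$. By polarization,
\begin{equation}\label{eq:reduction}
\Delta_m\le8\max_{u\in T_0}|B(u,u)|,\qquad T_0:=\Big\{\frac{x\pm y}2\colon x,y\in\mathcal N\Big\}.
\end{equation}
With $s:=50\kappa$, the bound \eqref{eq:net} gives $\log|T_0|\le sL$.

\medskip
\noindent\emph{Step 2. Choice of the norm.} Let $q:=L+1\ge2$, and let $E$ be $\mathcal H$ with the norm $\|\cdot\|_q$, regarded as a real space. It is $2$-smooth with $S^2=L$. We have $\|a\|_q\le R$, where $R:=KN^{1/q}$ in setting (V) and $R:=Kd^{1/2+1/q}$ in setting (M).

Every $u\in T_0$ lies in the convex hull of $\Sigma$. By H\"older's inequality, $\|u\|_{q'}\le k^{1/2-1/q}$ in setting (V) and $\|u\|_{q'}\le r^{1/2-1/q}$ in setting (M). Since $(N/k)^{1/q}\le e$ and $(d/r)^{1/q}\le e$, respectively, it follows that
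\[
R\|u\|_{q'}\le e\sqrt\kappa\le\sqrt s.
\]
Thus the functionals $b\mapsto Rs^{-1/2}\re\ip{b}{u}$ with $u\in T_0$ form a set $T\subset B_{E^*}$. Their values at $a/R\in B_E$ are $s^{-1/2}\re\ip{a}{u}$, and these have second moment at most $1/s$. The second part of Corollary~\ref{cor:empirical} now gives
\[
\IE\max_{u\in T_0}|B(u,u)|\lesssim\sqrt\vartheta+\vartheta,\qquad\vartheta=\frac{sL\log s}m\lesssim\theta.
\]
In view of \eqref{eq:reduction}, this proves (I).
\end{proof}

\begin{proof}[Proof of (II)]
We use Bousquet's form of Talagrand's inequality \cite[Theorem~8.42]{FR13}. Let $Y=\sup_F\sum_{i=1}^mF(a_i)$, where $F$ ranges over a countable family of functions with $\IE F(a)=0$, $|F(a)|\le b$ and $\IE F(a)^2\le v$. Then
\[
\IP(Y\ge\IE Y+t)\le\exp\Big(-\frac{t^2/2}{mv+2b\,\IE Y+bt/3}\Big),\quad t>0.
\]
For $x\in\Sigma$ we have $|\ip{a}{x}|^2\le\kappa$. So the inequality applies with $b=v=\kappa$ to the functions $\pm(|\ip{\cdot}{x}|^2-\|x\|_2^2)$, where $x$ runs through a countable dense subset of $\Sigma$. For this family, $Y=m\Delta_m$.

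If $C$ is large enough, then (I) gives $\IE\Delta_m\le\delta/2$. Taking $t=m\delta/2$, we obtain
\[
\IP(\Delta_m>\delta)\le\exp\Big(-\frac{m\delta^2}{18\kappa}\Big)\le\eta.\qedhere
\]
\end{proof}

For the lower bounds we need Talagrand's minoration for Bernoulli processes \cite[Theorem~6.4.1]{Tal21}. It states that, if $t_1,\dots,t_M\in[-1,1]^m$ have mutual Euclidean distances at least $\alpha$, then
\begin{equation}\label{eq:sudakov}
\IE\max_{j\le M}\sum_{i=1}^m\varepsilon_it_{j,i}\gtrsim\min\{\alpha\sqrt{\log M},\alpha^2\}.
\end{equation}

\begin{lem}\label{lem:subspaces}
Let $V_1,\dots,V_M$, $M\ge2$, be distinct subspaces of index $\kappa_0$ in a finite vector space over $\IF_2$. Let $\omega_1,\omega_2,\dots$ be independent uniform points of that space. Then
\[
A_m:=\IE\max_{j\le M}\Big|\frac{\kappa_0}m\sum_{i=1}^m\mathbf 1_{V_j}(\omega_i)-1\Big|\gtrsim\min\Big\{1,\sqrt{\frac{\kappa_0\log M}m}\Big\}.
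\]
\end{lem}
\begin{proof}
Assume first that $m\ge m_0:=\lceil32\kappa_0\log M\rceil$. For $j\ne l$, the intersection $V_j\cap V_l$ contains at most half of each subspace. So $V_j\triangle V_l$ has probability at least $1/\kappa_0$. By Chernoff's bound, it receives fewer than $m/(2\kappa_0)$ of the points $\omega_1,\dots,\omega_m$ with probability at most $e^{-m/(8\kappa_0)}\le M^{-4}$.

Consequently, with probability at least $\frac12$, the vectors $t_j:=(\mathbf 1_{V_j}(\omega_i)-1/\kappa_0)_{i=1}^m$ have mutual distances at least $\alpha:=\sqrt{m/(2\kappa_0)}\ge\sqrt{\log M}$. Their entries are centered, so desymmetrization \cite[Lemma~6.3]{LT91} and \eqref{eq:sudakov} give
\[
\frac m{\kappa_0}A_m\ge\frac12\,\IE\max_{j\le M}\Big|\sum_{i=1}^m\varepsilon_it_{j,i}\Big|\gtrsim\sqrt{\frac{m\log M}{\kappa_0}}.
\]
This is the claim for $m\ge m_0$.

A mean of $m+1$ terms is the average of the means obtained by leaving out one term. By convexity, $A_m$ is therefore non-increasing in $m$, and $A_m\ge A_{m_0}\gtrsim1$ for $m<m_0$.
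\end{proof}

\begin{proof}[Proof of (III)]
Let $2^\ell$ be the largest power of two not exceeding $\min\{k,N/2\}$. Then $1\le\ell\le n-1$, and
\[
2^\ell\asymp k,\qquad\ell\asymp\log(2k),\qquad n-\ell\asymp\log(eN/k).
\]
For a subspace $W\subset\IF_2^n$ of dimension $\ell$, the unit vector $x=2^{-\ell/2}\mathbf 1_W$ belongs to $\Sigma$ and satisfies
\[
|\ip{a}{x}|^2=2^\ell\,\mathbf 1_{W^\perp}(\omega).
\]
Counting graphs of linear maps $\IF_2^\ell\to\IF_2^{n-\ell}$ shows that there are at least $2^{\ell(n-\ell)}$ such subspaces. Lemma~\ref{lem:subspaces} with $\kappa_0=2^\ell$ gives the lower bound. The matching upper bound is (I).
\end{proof}

\begin{proof}[Proof of (IV)]
Label the Pauli products as $P_\omega$, $\omega\in\IF_2^{2n}$, in the standard way. Then $P_\omega P_{\omega'}$ is a scalar multiple of $P_{\omega+\omega'}$, and the two factors commute exactly if $\omega$ and $\omega'$ are orthogonal for the standard symplectic form. Moreover, $\tr(P_\omega P_{\omega'})$ equals $d$ for $\omega=\omega'$ and vanishes otherwise.

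Let $r_0=2^{n-\ell}$ be the largest power of two not exceeding $\min\{r,d/2\}$. Then $1\le\ell\le n$, and
\[
r_0\asymp r,\qquad\ell\asymp\log(ed/r),\qquad n\asymp\log(2dr)\asymp\log(2d).
\]
Let $V\subset\IF_2^{2n}$ be a subspace of dimension $\ell$ on which the symplectic form vanishes, and let $v_1,\dots,v_\ell$ be a basis of $V$. Then
\[
\Pi:=\prod_{j=1}^\ell\frac{\mathrm{Id}+P_{v_j}}2=2^{-\ell}\sum_{v\in V}\pm P_v
\]
is an orthogonal projection of rank $r_0$. Hence the unit vector $x=\Pi/\sqrt{r_0}$ belongs to $\Sigma$, and
\[
|\ip{\sqrt d\,P_\omega}{x}|^2=dr_0\,\mathbf 1_V(\omega).
\]
The index of $V$ is $2^{2n-\ell}=dr_0$. Counting ordered bases shows that the number of these subspaces is
\[
M=\prod_{i=0}^{\ell-1}\frac{2^{2n-i}-2^i}{2^\ell-2^i}\ge\prod_{i=0}^{\ell-1}2^{2n-\ell-i}\ge2^{\ell n/2}.
\]
Lemma~\ref{lem:subspaces} with $\kappa_0=dr_0$ gives the lower bound, and (I) gives the upper bound.
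\end{proof}

\section{Large subsets of orthonormal systems}\label{sec:subsets}

Bourgain and Talagrand showed that a uniformly bounded orthonormal system of $N$ functions contains a subset of proportional size on whose span the $L_1$- and $L_2$-norms are equivalent up to a factor of order $\sqrt{\log N\log\log N}$; see \cite{Tal98}. Subsets of arbitrary size were treated in \cite{GMPT08}, where the following estimate appears with $(\log\mu)^{5/2}$ in place of $\sqrt{\log(2\mu)}$. Our version has the Bourgain--Talagrand order for every fixed proportion. The deduction follows \cite{GMPT08}, with Theorem~\ref{thm:gauss} as the new input.

\begin{cor}
Let $\varphi_1,\dots,\varphi_N$ be real orthonormal functions on a probability space with $|\varphi_l|\le K$. Let $2\le m\le N$ and put $\mu:=K\sqrt{(N/m)\log(2m)}$. Then there is a set $I\subset\{1,\dots,N\}$ with $|I|\ge N-m$ such that
\[
\|\psi\|_{L_2}\lesssim\mu\sqrt{\log(2\mu)}\,\|\psi\|_{L_1}\quad\text{for all }\psi\in\operatorname{span}\{\varphi_l\colon l\in I\}.
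\]
\end{cor}
\begin{proof}
Note that $\mu\ge1$. Let $q:=4+\log\mu$, and let $E$ be the span of all $\varphi_l$ with the $L_q$-norm, so that $S^2=q-1$. Put $\rho:=C_1\mu S$, where $C_1\ge1$ is an absolute constant chosen below.

Let $T$ consist of the functions $\psi$ in this span with $\|\psi\|_{L_{q'}}\le1$ and $\|\psi\|_{L_2}=\rho$, acting on $E$ by integration. Let $a:=\varphi_\omega/K\in B_E$, with $\omega$ uniform in $\{1,\dots,N\}$. Then $\IE\ip{a}{\psi}^2=1/s$ for all $\psi\in T$, where $s:=K^2N/\rho^2$.

The first part of Corollary~\ref{cor:empirical} applies with $\vartheta=C_1^{-2}$. If $C_1$ is large enough, there are thus indices $\omega_1,\dots,\omega_m$ for which $Z<1/s$. In particular, no $\psi\in T$ is orthogonal to all of $\varphi_{\omega_1},\dots,\varphi_{\omega_m}$. Let $I$ be the set of the remaining indices. By homogeneity and H\"older's inequality, every $\psi\in\operatorname{span}\{\varphi_l\colon l\in I\}$ satisfies
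\[
\|\psi\|_{L_2}\le\rho\|\psi\|_{L_{q'}}\le\rho\|\psi\|_{L_1}^{1-2/q}\|\psi\|_{L_2}^{2/q}.
\]
Hence $\|\psi\|_{L_2}\le\rho^{1+2/(q-2)}\|\psi\|_{L_1}$. Since $\rho\le C_1e^q\sqrt q$ and $q\ge4$, the factor $\rho^{2/(q-2)}$ is bounded by an absolute constant. Finally, $\rho\lesssim\mu\sqrt{\log(2\mu)}$.
\end{proof}

\end{document}
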